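\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fg{{\mathfrak g}}
\def\be{{\mathbf e}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}

\let\epsilon\varepsilon
\let\phi=\varphi

\begin{document}
\title[Hilbert-Kunz limits in mixed characteristic]{Hilbert-Kunz limits and graded families of ideals in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Monsky's existence theorem for Hilbert-Kunz multiplicity to mixed characteristic. If $R$ is any $d$-dimensional Noetherian local ring of residue characteristic $p>0$ and $(f_1,\ldots,f_r)$ is $m_R$-primary, then
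$$
\lim_{e\rightarrow\infty}\frac{\ell_R(R/(f_1^{p^e},\ldots,f_r^{p^e}))}{p^{ed}}
$$
exists. We characterize the local rings of residue characteristic $p$ in which such limits exist for all sums and intersections of graded families of $m_R$-primary ideals. We also obtain limits for the $p$-torsion in the higher cohomology of powers of a line bundle.
\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a local ring of dimension $d>0$. Building on the method of Okounkov \cite{Ok}, Lazarsfeld and Musta\c{t}\u{a} \cite{LM} and Kaveh and Khovanskii \cite{KK}, Cutkosky \cite{C} has shown that $\ell_R(R/I_n)/n^d$ converges for every graded family $\{I_n\}$ of $m_R$-primary ideals precisely when the nilradical of $\hat R$ has dimension less than $d$. One of the advances of \cite{C} is that $R$ need not contain a field.

The other basic limit theorem for colengths is due to Monsky \cite{Mo}, following work of Kunz \cite{Ku}. If $R$ has characteristic $p>0$ and $(f_1,\ldots,f_r)$ is $m_R$-primary, then the Hilbert-Kunz multiplicity
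\begin{equation}\label{I1}
\lim_{e\rightarrow\infty}\frac{\ell_R(R/(f_1^{p^e},\ldots,f_r^{p^e}))}{p^{ed}}
\end{equation}
exists. There are many extensions in characteristic $p$, including those of Hern\'andez and Jeffries \cite{HJ}, Polstra and Tucker \cite{PT}, Taylor \cite{Ta} and Meng \cite{Me}. They all use the Frobenius endomorphism of $R$.

The lengths in (\ref{I1}) make sense in every local ring. If $r=d$, the limit exists by Lech's formula \cite{Le}. If $r>d$ and $R$ has mixed characteristic, neither Cutkosky's theorem nor Monsky's applies. The ideals $(f_1^n,\ldots,f_r^n)$ do not form a graded family, and there is no Frobenius. Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} (see also \cite{DY}) define a perfectoid Hilbert-Kunz multiplicity in this setting. It is a normalized length over a non-Noetherian extension of $R$, and it does not compute (\ref{I1}) (Example \ref{ExampleTilt}).

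In this paper we prove that (\ref{I1}) exists whenever the {\it residue field} has characteristic $p$.

\begin{Theorem}(Corollary \ref{CorHK})\label{TheoremI1}
Suppose that $R$ is a local ring of dimension $d>0$ and residue characteristic $p>0$, $M$ is a finitely generated $R$-module, and $\fa_1,\ldots,\fa_r$ are ideals whose sum is $m_R$-primary. Then there is a continuous function $\theta:\RR\rightarrow\RR$ of period $1$ such that
$$
\ell_R(M/(\fa_1^n+\cdots+\fa_r^n)M)=\theta(\log_pn)\,n^d+o(n^d).
$$
In particular, the limit (\ref{I1}) exists.
\end{Theorem}

The ring may be nonreduced, nonexcellent or ramified, and its residue field may be imperfect. We say that a function with an expansion as in Theorem \ref{TheoremI1} has {\it $p$-periodic growth of order $d$}.

The function $\theta$ cannot be replaced with a constant in this generality. This is known from examples in characteristic $p$ (see \cite{BLM} and Example \ref{ExampleOsc}). We do not know whether $\theta$ must be constant when $p$ is a nonzerodivisor in $R$, so the existence of the limit over {\it all} $n$ in such rings is left open.

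The criterion of \cite{C} also governs ideals that are built from several graded families.

\begin{Theorem}(Theorem \ref{TheoremFam})\label{TheoremI2}
Suppose that $R$ is a local ring of dimension $d>0$ and residue characteristic $p>0$, and let $N$ be the nilradical of $\hat R$. The following are equivalent:
\begin{enumerate}
\item[1)] $\dim N<d$.
\item[2)] If $J_n$ is formed from the $n$-th members of finitely many graded families of $m_R$-primary ideals by a fixed sequence of sums and intersections, then $\ell_R(R/J_n)$ has $p$-periodic growth of order $d$.
\item[3)] For all such $J_n$, the sequence $\ell_R(R/J_{p^e})/p^{ed}$ converges.
\end{enumerate}
\end{Theorem}

For one or two families, 1) implies 2) by \cite{C}, since an intersection of graded families is a graded family. The new case is that of three or more. That 3) implies 1) comes from the example of Dao and Smirnov in Theorem 5.2 \cite{C}.

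\subsection{Torsion in the cohomology of line bundles}
The higher asymptotic cohomology of a line bundle was defined as a limsup by K\"uronya \cite{Kur}; see \cite{Li} for proper schemes over a field. Over a discrete valuation ring, the growth of the lengths of higher cohomology modules is estimated by Burgos Gil, Gubler, Jell, K\"unnemann and Martin \cite{BGJKM} in their study of non-archimedean volumes. We obtain an asymptotic formula.

\begin{Theorem}(Theorem \ref{TheoremCoh})\label{TheoremI3}
Suppose that $V$ is a discrete valuation ring of residue characteristic $p>0$, $X$ is a flat projective $V$-scheme of dimension $d$, and $\mathcal L$ is a line bundle on $X$ which is ample on the generic fiber. Then for $i>0$, the length $\ell_V(H^i(X,\mathcal L^n))$ has $p$-periodic growth of order $d$. In particular,
$$
\lim_{e\rightarrow\infty}\frac{\ell_V(H^i(X,\mathcal L^{p^e}))}{p^{ed}}
$$
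exists.
\end{Theorem}

\subsection{The method}
Let $W$ be the ring of Witt vectors of an algebraically closed field of characteristic $p$. We first reduce to a hypersurface $F=0$ in a power series ring. By differentiating, we show that the thickening $F^k=0$ has almost exactly $k$ times the colength of the hypersurface, provided that $k$ is a small multiple of $n$. The equation $F$ then becomes one more ideal whose powers are taken. This reduces the problem to a power series ring over $W$ or $W/p^jW$. The loss of at most one order of vanishing with each derivative is a familiar device, used for instance in \cite{EKL}.

Over $W/p^jW$, a lift of Frobenius suffices. Over $W$, we use Scholze's approximation lemma \cite{Sch} to extract roots of the ideals, up to integral closure. This brings us to ideals {\it containing $p$} in a ring
$$
B/(p-z^Q),\qquad B=W[[x_1,\ldots,x_{d-1},z]].
$$
It does not bring us to characteristic $p$, since high powers of these ideals do not contain $p$.

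A lift of Frobenius on $B$ multiplies the exponents by approximately $p$, but it also moves the hypersurface $p=z^Q$ to $p=z^{pQ}$, as in the theory of Fargues and Fontaine \cite{FF}. So it does not compare two terms of our sequence directly. What it does show is that many terms of the sequence can be read off from a {\it single} $B$-module, by restricting to different hypersurfaces.

We compare each of these restrictions with the $p$-adic filtration of that module. The length on one hypersurface could be exceptionally large. However, a second use of differentiation shows that such an excess persists on a proportionally large thickening. It then forces a definite drop in the lengths of the $p$-adic graded pieces. These lengths are decreasing and nonnegative, so the excess must tend to zero. The argument also gives a formula for the limit, which is independent of the ramification index $Q$ (Theorem \ref{TheoremCore}).

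\section{Notation and conventions}
Local rings are Noetherian. The maximal ideal of $R$ is $m_R$, and $\ell_R$ or $\ell$ denotes length. If $\dim R=d$, a {\it top prime} is a prime $P$ with $\dim R/P=d$, and $R^{\circ}$ is the set of elements which are in no top prime. An ideal has finite colength if it is $m_R$-primary or equal to $R$. A graded family $\{I_n\}$ satisfies $I_0=R$ and $I_mI_n\subset I_{m+n}$.

We fix a prime $p$. The letter $q$ always denotes a power of $p$, and limits in $q$ are taken through such powers. $W$ is the ring of Witt vectors of an algebraically closed field of characteristic $p$.

The standard basis of $\ZZ^s$ is $\be_1,\ldots,\be_s$. For $t\in\RR^r$, put $|t|=\max_j|t_j|$. The round up $\lceil t\rceil$, the sum $t+a$ with a number $a$, and inequalities are understood in each coordinate.

\begin{Definition}
A function $f$, defined on large integers, has $p$-periodic growth of order $d$ if $f(n)=\theta(\log_pn)n^d+o(n^d)$ for a continuous function $\theta$ of period $1$.
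\end{Definition}

For fixed $d$ these functions form a vector space.

\begin{Lemma}\label{LemmaPer}
Let $d>0$. Each of the following implies that $f$ has $p$-periodic growth of order $d$.
\begin{enumerate}
\item[1)] For every $\epsilon>0$ there is a function $g$ with $p$-periodic growth of order $d$ such that $\limsup|f(n)-g(n)|/n^d\le\epsilon$.
\item[2)] $f(n+1)-f(n)=O(n^{d-1})$, and $f(aq)/q^d$ converges for every positive integer $a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Every tail of the sequence $\log_pn$ is dense modulo $1$. So in 1), the periodic functions of the approximations are uniformly Cauchy as $\epsilon\rightarrow0$, and we take $\theta$ to be their limit.

In 2), the functions $\Phi_q(t)=f(\lceil qt\rceil)/q^d$ on $[1,p]$ satisfy
$$
|\Phi_q(t)-\Phi_q(t')|\le\gamma(|t-t'|+1/q)
$$
for a constant $\gamma$, and they converge at the points of $\ZZ[1/p]$. Hence they converge uniformly to a continuous function $\Phi$. We have $\Phi(p)=p^d\Phi(1)$, and we take $\theta(u)=\Phi(p^u)/p^{ud}$ for $0\le u\le 1$.
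\end{proof}

We will also use repeatedly that a sequence converges if, for every $\epsilon>0$, it is eventually within $\epsilon$ of a convergent sequence.

\section{Systems of ideals}\label{SecSys}
In this section $R$ is a local ring of dimension $d>0$ and $M$ is a finitely generated $R$-module. To treat intersections and cohomology along with sums, we work with submodules of a free module.

\begin{Definition}
A system $\sigma$ on $R$ consists of ideals $\fa_1,\ldots,\fa_r$ of $R$ and vectors $v_1,\ldots,v_r\in\ZZ^s$ such that, for each $i$, the sum of the $\fa_j$ with $v_j=\be_i$ has finite colength. For $n\in\NN^r$, let
$$
E_{\sigma}(n)=\sum_{j=1}^r\fa_j^{n_j}v_j\subset R^s,\qquad
\Lambda_{\sigma}(M,n)=\ell_R\bigl(M\otimes_R(R^s/E_{\sigma}(n))\bigr).
$$
The system is convergent on $M$ if $\lim_q\Lambda_{\sigma}(M,\lceil qt\rceil)/q^d$ exists for all $t\in\RR_{>0}^r$.
\end{Definition}

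There is a constant $C$ such that
\begin{equation}\label{eqC}
m_R^{C|n|}R^s\subset E_{\sigma}(n)\quad\mbox{for all }n.
\end{equation}
The estimates of this section are of a kind that is standard in Hilbert-Kunz theory; compare \cite{Mo} and \cite{PT}.

\begin{Lemma}\label{LemmaEst}
For $c\in R^{\circ}$ there is a constant $\gamma=\gamma(M,c)$ with the following property. If $E,E'\subset M^s$ are submodules with $c^bE\subset E'$ and $m_R^aM^s\subset E'$, where $a\ge1$, then
$$
\ell(M^s/E')\le\ell(M^s/E)+\gamma sba^{d-1}.
$$
\end{Lemma}

\begin{proof}
The module $(E+E')/E'$ lies in the kernel of $c^b$ on $M^s/E'$. This kernel has the same length as the cokernel, which is at most $sb\,\ell(M/(cM+m_R^aM))$. Finally, $\dim M/cM<d$.
\end{proof}

\begin{Lemma}\label{LemmaLip}
Given $\sigma$ and $M$, there are constants $\gamma$ and $n_0\ge 1$ such that for $n,n'\ge n_0$,
$$
|\Lambda_{\sigma}(M,n)-\Lambda_{\sigma}(M,n')|\le\gamma\,|n-n'|\max\{|n|,|n'|\}^{d-1}.
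$$
\end{Lemma}

\begin{proof}
The localization of $R$ at a top prime is Artinian. So for large $n_0$, all $\fa_j^{n_0}/\fa_j^{n_0+1}$ vanish at the top primes, and are killed by one element $c\in R^{\circ}$. Then $c^{|n-n'|}E_{\sigma}(n)\subset E_{\sigma}(n')$, and the same holds with $n$ and $n'$ interchanged. Apply Lemma \ref{LemmaEst} and (\ref{eqC}).
\end{proof}

\begin{Lemma}\label{LemmaGen}
If $M'$ is finitely generated and $M_P\cong M'_P$ for all top primes $P$, then $\Lambda_{\sigma}(M,n)-\Lambda_{\sigma}(M',n)=O(|n|^{d-1})$.
\end{Lemma}

\begin{proof}
The modules become isomorphic after inverting $R^{\circ}$. So there is a map $M\rightarrow M'$ whose cokernel $D$ has dimension less than $d$. By right exactness and (\ref{eqC}),
$$
\Lambda_{\sigma}(M',n)\le\Lambda_{\sigma}(M,n)+s\,\ell(D/m_R^{C|n|}D).
$$
Now interchange $M$ and $M'$.
\end{proof}

\begin{Lemma}\label{LemmaPrim}
If every system whose ideals all have finite colength is convergent on $M$, then every system is convergent on $M$.
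\end{Lemma}

\begin{proof}
Fix $\sigma$, $t$ and $0<\epsilon<\min t_j$. Choose an integer $c$ with $c\epsilon\ge C(|t|+1)$. Let $\sigma'$ be the system with ideals $\fa_j+m_R^c$ and the same vectors. Put $n=\lceil qt\rceil$ and $b=\lceil q\epsilon\rceil$. Since $(\fa_j+m_R^c)^{n_j}\subset\fa_j^{n_j-b}+m_R^{cb}$, formula (\ref{eqC}) gives
$$
E_{\sigma}(n)\subset E_{\sigma'}(n)\subset E_{\sigma}(n-b).
$$
By Lemma \ref{LemmaLip} for $\sigma$, the lengths for $\sigma$ and $\sigma'$ differ by at most $\gamma\epsilon q^d$ for large $q$, with $\gamma$ independent of $\epsilon$.
\end{proof}

\section{Thickenings of hypersurfaces}\label{SecThick}
In this section $B=W'[[x_1,\ldots,x_a]]$, where $W'$ is $W$ or $W/p^jW$. Let $F\in m_B$ and $H=B/FB$. We assume that $\dim H=d>0$, that $\dim B=d+1$, and that the image of $g=\partial F/\partial x_a$ is in $H^{\circ}$.

\begin{Proposition}\label{PropThick}
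Suppose that $\fa_j\subset B$ and $v_j\in\ZZ^s$ induce a system $\sigma$ on $H$. Let $E(n)=\sum\fa_j^{n_j}v_j\subset B^s$. There are constants $\gamma$ and $n_0$ such that for $k\ge1$ and $n\ge k+n_0$,
$$
0\le k\Lambda_{\sigma}(H,n)-\ell\bigl(B^s/(E(n)+F^kB^s)\bigr)\le\gamma k^2|n|^{d-1}.
$$
\end{Proposition}

\begin{proof}
The $F$-adic filtration of $B^s/(E(n)+F^kB^s)$ has quotients $B^s/K_i$ for $0\le i<k$, where
$$
K_i=\{u\in B^s\mid F^iu\in E(n)+F^{i+1}B^s\}.
$$
Since $K_i\supset E(n)+FB^s$, the first inequality holds.

For $f\in B$, let $D_i(f)$ be the coefficient of $T^i$ in $f(x_1,\ldots,x_a+T)$. For every ideal $\fa$ and $b\ge i$ we have $D_i(\fa^b)\subset\fa^{b-i}$. Also $D_i(F^if)\equiv g^if$ modulo $F$. Let $D_i$ act on each coordinate of $B^s$. As the $v_j$ are constant vectors, $D_iE(n)\subset E(n-i)$. Applying $D_i$ to the condition which defines $K_i$, we get
$$
g^iK_i\subset E(n-i)+FB^s.
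$$
By Lemmas \ref{LemmaEst} and \ref{LemmaLip} on $H$, there are constants $\gamma_1,\gamma_2$ with
$$
\ell(B^s/K_i)\ge\Lambda_{\sigma}(H,n-i)-\gamma_1i|n|^{d-1}\ge\Lambda_{\sigma}(H,n)-\gamma_2i|n|^{d-1}.
$$
Summing over $i<k$ gives the second inequality.
\end{proof}

\begin{Corollary}\label{CorThick}
If every system on $B$ is convergent on $B$, then every system on $H$ is convergent on $H$.
\end{Corollary}

\begin{proof}
Given $\sigma$ on $H$, take the preimages of its ideals in $B$, with the same vectors, and add the $s$ pairs $(FB,\be_i)$. This is a system on $B$. Fix $t$ and $0<\delta<\min t_j$. By hypothesis,
$$
\frac{\ell\bigl(B^s/(E(\lceil qt\rceil)+F^{\lceil q\delta\rceil}B^s)\bigr)}{\lceil q\delta\rceil\,q^d}
$$
converges. By Proposition \ref{PropThick}, it is eventually within $\gamma\delta$ of $\Lambda_{\sigma}(H,\lceil qt\rceil)/q^d$, with $\gamma$ independent of $\delta$.
\end{proof}

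\section{Limits modulo a power of $p$}\label{SecFrob}
Let $B=W[[x_1,\ldots,x_d]]$ with $d>0$. Let $\phi:B\rightarrow B$ act as the Frobenius automorphism on $W$ and send $x_i$ to $x_i^p$. Then $\phi(f)\equiv f^p$ modulo $p$. For a submodule $E\subset B^s$, we write $\phi(E)$ for the submodule generated by its image. The map $\phi$ is finite free of rank $p^d$, and is bijective on the residue field. Thus
\begin{equation}\label{eqPhi}
\ell(B^s/\phi(E))=p^d\,\ell(B^s/E).
\end{equation}

\begin{Lemma}\label{LemmaFrob}
Let $\fa=(g_1,\ldots,g_{\mu})\subset B$ and $\fb=(g_1^p,\ldots,g_{\mu}^p)$. Suppose that $\eta\in B$ is such that both $\phi(\fa)+\eta B$ and $\fb+\eta B$ contain $p$. Then for $k\ge1$, $\kappa\ge k+\mu$ and $n\ge0$,
$$
\phi(\fa^{n+\kappa})\subset\fa^{pn}+\eta^kB
\quad\mbox{and}\quad
\fa^{p(n+\kappa)}\subset\phi(\fa^n)+\eta^kB.
$$
\end{Lemma}

\begin{proof}
The hypothesis gives $\phi(\fa)+\eta B=\fb+\eta B$. Raising to the power $n+k$, we obtain
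$$
\phi(\fa)^{n+k}\subset\fb^n+\eta^kB\quad\mbox{and}\quad\fb^{n+k}\subset\phi(\fa)^n+\eta^kB.
$$
Now $\fb^n\subset\fa^{pn}$. Also $\fa^{p(n+k+\mu)}\subset\fb^{n+k}$, as we see by dividing the exponents of a monomial in the $g_i$ by $p$.
\end{proof}

\begin{Proposition}\label{PropNil}
For $j\ge1$, every system on $B/p^jB$ is convergent on $B/p^jB$.
\end{Proposition}

\begin{proof}
Lift the ideals to $B$, and write $\Lambda(n)=\Lambda_{\sigma}(B/p^jB,n)$. Apply Lemma \ref{LemmaFrob} with $\eta=p$ and $k=j$. Since $\phi$ fixes $p$ and the vectors of the system, (\ref{eqPhi}) gives a constant $\kappa$ with
$$
\Lambda(pn)\le p^d\Lambda(n+\kappa)\quad\mbox{and}\quad p^d\Lambda(n)\le\Lambda(pn+p\kappa).
$$
By Lemma \ref{LemmaLip}, $\Lambda(\lceil pqt\rceil)=p^d\Lambda(\lceil qt\rceil)+O(q^{d-1})$. Hence $\Lambda(\lceil qt\rceil)/q^d$ is a Cauchy sequence.
\end{proof}

\section{Limits for ideals containing $p$}\label{SecCore}
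We begin by comparing the filtrations defined by two elements whose difference acts nilpotently.

\begin{Lemma}\label{LemmaTwo}
Let $M$ be a module over a commutative ring, and let $\pi,\xi$ be ring elements with $(\pi-\xi)^JM=0$. Suppose that $M/\pi M$ has finite length, and put $h(j)=\ell(M/\pi^jM)$. Then for $k\ge1$ and $K\ge\max\{k,J\}$,
$$
\frac kK h(K-J)\le\ell(M/\xi^kM)\le\frac kK h(K+J)+h(k+J)+h(K+J)-h(K+k+2J).
$$
\end{Lemma}

\begin{proof}
Put $h'(j)=\ell(M/\xi^jM)$. By the binomial theorem, $\pi^{j+J}$ acts on $M$ as a multiple of $\xi^j$, and $\xi^{j+J}$ acts as a multiple of $\pi^j$. So $h'$ is finite and
$$
h(K-J)\le h'(K)\le h(K+J).
$$
Multiplication by $\xi$ maps $\xi^jM/\xi^{j+1}M$ onto $\xi^{j+1}M/\xi^{j+2}M$. Thus $h'$ is concave with $h'(0)=0$, and so
\begin{equation}\label{eqConc}
h'(K+k)-h'(K)\le\frac kKh'(K)\le h'(k).
\end{equation}
This proves the lower bound.

Consider the exact sequence
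$$
M/\xi^KM\stackrel{\xi^k}{\longrightarrow}M/\xi^{K+k}M\rightarrow M/\xi^kM\rightarrow0.
$$
The kernel of the first map is the image of $(0:_M\xi^k)$ in $M/\xi^KM$. This image therefore has length $h'(k)+h'(K)-h'(K+k)$. We have
$$
(0:_M\xi^k)\subset(0:_M\pi^{k+J})\quad\mbox{and}\quad\pi^{K+J}M\subset\xi^KM.
$$
So the image is a subquotient of the image of $(0:_M\pi^{k+J})$ in $M/\pi^{K+J}M$. Computing the length of the latter in the same way, we get
$$
h'(k)+h'(K)-h'(K+k)\le h(k+J)+h(K+J)-h(K+k+2J).
$$
Adding the first inequality of (\ref{eqConc}) and using $h'(K)\le h(K+J)$ gives the upper bound.
\end{proof}

The next theorem is the main step of the paper.

\begin{Theorem}\label{TheoremCore}
Let $B=W[[x_1,\ldots,x_{d-1},z]]$, let $Q$ be a positive integer, and let $A=B/(p-z^Q)$. Suppose that $\fg_1,\ldots,\fg_r$ are ideals of $B$ containing $z^Q$, which together with $v_1,\ldots,v_r\in\ZZ^s$ induce a system on $B/pB$. Let $E(n)=\sum\fg_j^{n_j}v_j$. For fixed $t\in\RR_{>0}^r$, put
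$$
w(j)=\lim_{q\rightarrow\infty}\frac{\ell\bigl(B^s/(E(\lceil qt\rceil)+p^jB^s)\bigr)}{q^d}.
$$
Then the $\fg_j$ and $v_j$ induce a system $\sigma$ on $A$, and
\begin{equation}\label{eqFormula}
\lim_{q\rightarrow\infty}\frac{\Lambda_{\sigma}(A,\lceil qt\rceil)}{q^d}=\lim_{j\rightarrow\infty}\frac{w(j)}{j}.
\end{equation}
In particular, $\sigma$ is convergent on $A$, and the limit does not change if $Q$ is increased.
\end{Theorem}

\begin{proof}
Since $\fg_j+pB=\fg_j+(p-z^Q)B$, we do get a system on $A$. The limit $w(j)$ exists by Proposition \ref{PropNil}. The function $w$ is nondecreasing and concave, being a limit of such functions, and $w(0)=0$. Hence
$$
\lambda=\lim_{j\rightarrow\infty}(w(j+1)-w(j))=\lim_{j\rightarrow\infty}\frac{w(j)}j
$$
exists. Put $a_q=\Lambda_{\sigma}(A,\lceil qt\rceil)/q^d$. We must show that $a_q\rightarrow\lambda$.

Let $\phi$ be as in Section \ref{SecFrob}, with $z$ as the last variable. For $m\ge0$, let
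$$
\xi_m=\phi^m(p-z^Q)=p-z^{p^mQ}.
$$
Choose $\mu$ such that each $\fg_j$ has $\mu$ generators, one of which is $z^Q$. The element $\phi(z^Q)=(z^Q)^p$ divides $p-\xi_{m+1}$. So Lemma \ref{LemmaFrob} applies to each $\fg=\fg_j$ with $\eta=\xi_{m+1}$, for every $m\ge0$.

Let $k\ge1$ and $\kappa=k+\mu$. We claim that for all $b,m\ge0$,
\begin{equation}\label{eqIter}
\phi^m(\fg^{b+2\kappa})\subset\fg^{p^mb+2\kappa}
\quad\mbox{and}\quad
\fg^{p^m(b+2\kappa)-2\kappa}\subset\phi^m(\fg^b)
\quad\mbox{modulo }\xi_m^k.
\end{equation}
This is clear for $m=0$. Assume it for $m$, apply $\phi$, and work modulo $\xi_{m+1}^k$. By Lemma \ref{LemmaFrob}, and since $p\kappa\ge2\kappa$,
$$
\phi(\fg^{p^mb+2\kappa})\subset\fg^{p^{m+1}b+p\kappa}\subset\fg^{p^{m+1}b+2\kappa}
$$
and
$$
\fg^{p^{m+1}(b+2\kappa)-2\kappa}\subset\fg^{p^{m+1}(b+2\kappa)-p\kappa}\subset\phi(\fg^{p^m(b+2\kappa)-2\kappa}).
$$
This proves (\ref{eqIter}) for $m+1$.

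Fix $0<\delta<\frac14\min t_j$. For large $q$, put
$$
n=\lceil qt\rceil,\qquad k=\lceil q\delta\rceil,\qquad M_m=B^s/E(\lceil p^mqt\rceil).
$$
We have $p^m(n-1)\le\lceil p^mqt\rceil\le p^mn$. So (\ref{eqIter}) gives
$$
\phi^m(E(n+2\kappa))\subset E(\lceil p^mqt\rceil)\subset\phi^m(E(n-2\kappa-1))\quad\mbox{modulo }\xi_m^kB^s.
$$
By (\ref{eqPhi}), the number $\ell(M_m/\xi_m^kM_m)/p^{md}$ lies between
$$
\ell\bigl(B^s/(E(n-2\kappa-1)+\xi_0^kB^s)\bigr)\quad\mbox{and}\quad\ell\bigl(B^s/(E(n+2\kappa)+\xi_0^kB^s)\bigr).
$$
The ring $A$ is a $d$-dimensional domain of characteristic zero, so $\partial\xi_0/\partial z=-Qz^{Q-1}$ is in $A^{\circ}$. By Proposition \ref{PropThick} with $F=\xi_0$ and Lemma \ref{LemmaLip}, both bounds are $k\Lambda_{\sigma}(A,n)+O(k^2q^{d-1})$. Only the fixed ring $A$ and system $\sigma$ enter in these two estimates. Thus there is a constant $\gamma$, independent of $m$, $q$ and $\delta$, such that
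\begin{equation}\label{eqMain}
\left|\frac{\ell(M_m/\xi_m^kM_m)}{k\,(p^mq)^d}-a_q\right|\le\gamma\frac kq
\end{equation}
for all $m\ge0$, once $q$ is large in terms of $\delta$.

Let $J=\lceil|t|\rceil q$. Since $z^Q$ is in every $\fg_j$, the element $(p-\xi_m)^J=(z^Q)^{p^mJ}$ kills $M_m$. Note that $J$ is independent of $m$. For each $j$,
$$
\lim_{m\rightarrow\infty}\frac{\ell(M_m/p^jM_m)}{(p^mq)^d}=w(j).
$$
Apply Lemma \ref{LemmaTwo} to $M_m$ with $\pi=p$ and $\xi=\xi_m$, divide by $k(p^mq)^d$, and let $m\rightarrow\infty$. By (\ref{eqMain}), for all large $K$,
$$
a_q\ge\frac{w(K-J)}K-\gamma\frac kq
$$
and
$$
a_q\le\frac{w(K+J)}K+\frac{w(k+J)+w(K+J)-w(K+k+2J)}k+\gamma\frac kq.
$$
Now let $K\rightarrow\infty$. Then $w(K+k+2J)-w(K+J)\rightarrow(k+J)\lambda$, and we obtain
$$
-\gamma\frac kq\le a_q-\lambda\le\frac{k+J}k\left(\frac{w(k+J)}{k+J}-\lambda\right)+\gamma\frac kq.
$$
As $q\rightarrow\infty$, the factor $(k+J)/k$ stays bounded, the expression in parentheses tends to $0$, and $k/q\rightarrow\delta$. Hence $\limsup|a_q-\lambda|\le\gamma\delta$. Since $\delta$ can be arbitrarily small, (\ref{eqFormula}) follows.
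\end{proof}

The number $w(1)$ is the corresponding limit in the characteristic $p$ ring $B/pB$. The following example shows that the limits in mixed characteristic need not approach those in characteristic $p$ as $Q\rightarrow\infty$.

\begin{Example}\label{ExampleTilt}
Let $A=W[[x,z]]/(p-z^Q)$ and $I_q=(x^q,z^q,(x+z)^q)$. Then
$$
\limsup_{q\rightarrow\infty}\frac{\ell(A/I_qA)}{q^2}\le1-\frac1{2p^2}+\frac2Q.
$$
\end{Example}

\begin{proof}
Apply Theorem \ref{TheoremCore} with $s=1$, $t=(1,1,1)$ and the ideals $(x,z^Q)$, $(z)$ and $(x+z,z^Q)$ of $B=W[[x,z]]$. Let $I_q'$ be the sum of their $q$-th powers, and let $b=\lceil q/Q\rceil$. Then
$$
I_q\subset I_q'\subset(x^{q-b},z^q,(x+z)^{q-b}),
$$
so $\ell(I_q'A/I_qA)\le2bq$. For $q=p^e$ with $e\ge1$, we have $(x+z)^q\equiv(x^{q/p}+z^{q/p})^p$ modulo $p^2$. Thus $I_q+p^2B=\phi^{e-1}(I_p+p^2B)$. Since $(x+z)^p\notin(p^2,x^p,z^p)$, the colength of $I_p+p^2B$ is at most $2p^2-1$. By (\ref{eqPhi}), $w(2)\le2-p^{-2}$. By concavity, the limit (\ref{eqFormula}) is at most $w(2)/2$.
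\end{proof}

For the generators $x,z$ of $m_A$, the limit (\ref{I1}) is $1$. The perfectoid Hilbert-Kunz multiplicity of the regular ring $A$ is also $1$ \cite{CLMST}. Taking $Q>4p^2$, we see that in mixed characteristic (\ref{I1}) depends on the generators, and can differ from the perfectoid invariant.

\section{Limits in an arbitrary local ring}\label{SecGen}
Let $A_1=W[[x_1,\ldots,x_{d-1}]]$ with $d>0$. For a power $Q$ of $p$, let
$$
A_Q=A_1[p^{1/Q},x_1^{1/Q},\ldots,x_{d-1}^{1/Q}],
$$
with compatible choices of roots. Then $A_Q$ is isomorphic to the ring $A$ of Theorem \ref{TheoremCore}. It is free of rank $Q^d$ over $A_1$, with the same residue field.

We use one result on perfectoid rings. Let $T^{+}$ be the $p$-adic completion of
$$
T_0=\bigcup_QW[p^{1/Q},x_1^{1/Q},\ldots,x_{d-1}^{1/Q}],
$$
and let $T=T^{+}[1/p]$. Then $(T,T^{+})$ is a perfectoid affinoid algebra. Its tilt $T^{\flat}$ is a perfect ring with a multiplicative map $g\mapsto g^{\sharp}$ to $T$. Scholze's approximation lemma (Corollary 6.7(i) \cite{Sch}) gives, for $f\in T$ and $c\ge0$, an element $g\in T^{\flat}$ such that
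\begin{equation}\label{eqSch}
|f-g^{\sharp}|\le|p|^{1/2}\max\{|f|,|p|^c\}
\end{equation}
at every point of ${\rm Spa}(T,T^{+})$. These points are the continuous valuations of $T$ which are bounded by $1$ on $T^{+}$.

\begin{Lemma}\label{LemmaRoot}
Let $\fa\subset A_1$ have finite colength. There are powers $N$ and $Q$ of $p$ and an ideal $\fg\subset A_Q$ containing $p$ such that $\fg^N$ and $\fa A_Q$ have the same integral closure.
\end{Lemma}

\begin{proof}
Write $\fa=(f_1,\ldots,f_l,p^c)$, where $c\ge1$ and the $f_i$ are polynomials. Choose a power $N\ge c$ of $p$. Take $g_i$ as in (\ref{eqSch}) for $f_i$, and put $h_i=(g_i^{1/N})^{\sharp}$. At every point of ${\rm Spa}(T,T^{+})$,
$$
\max\{|f_i|,|p|^c\}=\max\{|h_i|,|p|^{c/N}\}^N.
$$
In particular $|h_i|\le1$ everywhere, so $h_i\in T^{+}$. Choose $G_i\in T_0$ with $G_i-h_i\in pT^{+}$. As $|p|\le|p|^{c/N}$, the last formula holds with $G_i$ in place of $h_i$. Take $Q\ge N$ so that all $G_i$ are in $A_Q$, and let $\fg=(G_1,\ldots,G_l,p^{c/N})$. Then $p\in\fg$.

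Let $\nu$ be a discrete valuation of the quotient field of $A_Q$ which dominates $A_Q$. Extend $\nu$ to a real valuation of an algebraic closure. It is nonnegative on $T_0$, and $0<\nu(p)<\infty$. So it extends by continuity to a point of ${\rm Spa}(T,T^{+})$, and we get $\nu(\fa A_Q)=N\nu(\fg)$. Such valuations determine integral closure in $A_Q$ (Theorem 6.8.3 \cite{SH}).
\end{proof}

\begin{Proposition}\label{PropReg}
Every system on $A_1$ is convergent on $A_1$.
\end{Proposition}

\begin{proof}
By Lemma \ref{LemmaPrim}, we may assume that the ideals $\fa_j$ of the system $\sigma$ have finite colength. Take $\fg_j$ and $N_j$ from Lemma \ref{LemmaRoot}, extended to a common ring $A_Q$. Both $\fa_jA_Q$ and $\fg_j^{N_j}$ are reductions of their integral closure. So there is a constant $b$ with
$$
\fa_j^{n+b}A_Q\subset\fg_j^{N_jn}\quad\mbox{and}\quad\fg_j^{N_j(n+b)}\subset\fa_j^nA_Q
$$
for all $n$ and $j$. Let $\tau$ be the system $(\fg_j,v_j)$ on $A_Q$, and put $t'_j=N_jt_j$. By Lemma \ref{LemmaLip},
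$$
Q^d\Lambda_{\sigma}(A_1,\lceil qt\rceil)=\Lambda_{\tau}(A_Q,\lceil qt'\rceil)+O(q^{d-1}).
$$
Write $A_Q=B/(p-z^Q)$ as in Theorem \ref{TheoremCore}. The preimages of the $\fg_j$ in $B$ contain $p$ and $z^Q$ and have finite colength. By that theorem, $\tau$ is convergent on $A_Q$.
\end{proof}

\begin{Theorem}\label{TheoremMain}
Suppose that $R$ is a local ring of dimension $d>0$ and residue characteristic $p>0$, $M$ is a finitely generated $R$-module, and $\sigma$ is a system on $R$. Then $\sigma$ is convergent on $M$. For each $t\in\RR_{>0}^r$, the function $n\mapsto\Lambda_{\sigma}(M,\lceil nt\rceil)$ has $p$-periodic growth of order $d$.
\end{Theorem}

\begin{proof}
The second statement follows from the first, by Lemma \ref{LemmaLip} and 2) of Lemma \ref{LemmaPer}. We prove the first by reducing to a hypersurface.

There is a flat local extension $R\rightarrow R'$ such that $R'$ is complete, has algebraically closed residue field, and satisfies $m_RR'=m_{R'}$ (Chapter 0, 10.3.1 \cite{EGA}). It preserves lengths and dimension. So we may assume that $R$ is complete with algebraically closed residue field. Then $R$ is a $W$-algebra.

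The module $M$ is isomorphic at all top primes to the direct sum, over the top primes $P$, of its images in $M_P$. By Lemma \ref{LemmaGen}, we may fix $P$ and replace $R$ and $M$ with their images in $R_P$ and $M_P$. Thus $P$ is nilpotent, $R\subset R_P$ and $M\subset M_P$. Let $\overline R=R/P$, with quotient field $L$.

We choose a finite local map $A=W[[x_1,\ldots,x_a]]\rightarrow R$, with image $\overline A$ in $\overline R$, as follows. If $L$ has characteristic zero, we take $a=d-1$ and $\overline A=A$, by Cohen's structure theorem. If $L$ has characteristic $p$, we take $a=d$ and $\overline A=A/pA$, with $L$ separable over the quotient field of $\overline A$. This is possible by the Cohen-Gabber theorem \cite{KS}, which says that a complete local domain of characteristic $p$ is finite and generically separable over a power series subring over a coefficient field. The coefficient field is unique here, since it is perfect.

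In both cases $L$ is generated over the quotient field of $\overline A$ by a separable element $\overline y$, which we may take in $m_{\overline R}$. Its minimal polynomial has coefficients in $\overline A$, since $\overline A$ is normal. It reduces to a power of the variable modulo $m_{\overline A}$, since $\overline A[\overline y]$ is local. Lift it to a monic polynomial $F\in A[Y]$, and put
$$
H=A[Y]/(F)=A[[Y]]/(F).
$$
By Hensel's lemma in the Artinian ring $R_P$, the element $\overline y$ lifts to a root $y\in R_P$ of $F$. The ring $R[y]$ is finite over $R$, with reduction $\overline R$. By Lemma \ref{LemmaGen}, we may replace $R$ and $M$ with $R[y]$ and $R[y]M\subset M_P$, extending the ideals. We then have a finite local map $H\rightarrow R$, and the image $\overline H$ of $H$ in $\overline R$ has quotient field $L$.

We next show that a system on $R$ which is extended from a system on $H$ is convergent on $M$. The lengths can be computed over $H$, as the residue fields agree.

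Suppose that $L$ has characteristic zero. Then $H=\overline H$ is a domain of dimension $d$, and $F'(Y)\ne0$ in $H$. By Proposition \ref{PropReg} and Corollary \ref{CorThick}, every system on $H$ is convergent on $H$. By Lemma \ref{LemmaGen}, it is convergent on $M$.

Suppose that $L$ has characteristic $p$. Then $\overline H=H/pH$, and $M$ is a module over the $d$-dimensional ring $H/p^bH$ for some $b$. The localization $H_{pH}$ is a discrete valuation ring with uniformizer $p$. So at $pH$, the module $M$ is isomorphic to a direct sum of modules $H/p^jH$. We have $F'(Y)\notin pH$ by separability. Hence convergence on $M$ follows from Proposition \ref{PropNil}, Corollary \ref{CorThick} and Lemma \ref{LemmaGen}.

It remains to approximate $\sigma$ by systems extended from $H$. By Lemma \ref{LemmaPrim}, we may assume that $m_R^{C_0}\subset\fa_j$ for all $j$. Choose $C_1$ with $m_R^{C_1}\subset m_HR$, an integer $N$ with $P^N=0$, and $c\in R\setminus P$ with $c\overline R\subset\overline H$. For $l\ge1$, let $\fb_j\subset H$ be the preimage of $\fa_j^l\overline R$. Then
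$$
m_R^{C_0C_1l}\subset\fb_jR\subset\fa_j^l+P
\quad\mbox{and}\quad
c\,\fa_j^l\subset\fb_jR+P.
$$
Consequently, for all $b\ge0$,
$$
\fb_j^{b+N}R\subset\fa_j^{lb}\quad\mbox{and}\quad c^{b+N}\fa_j^{l(b+N)}\subset\fb_j^bR.
$$
Let $\tau_l$ be the system $(\fb_jR,v_j)$. By Lemma \ref{LemmaEst}, for $n\ge N$,
$$
\Lambda_{\sigma}(M,l(n-N))\le\Lambda_{\tau_l}(M,n)
\le\Lambda_{\sigma}(M,l(n+N))+\gamma s(|n|+N)(C_0C_1l|n|)^{d-1},
$$
where $\gamma$ depends only on $M$ and $c$. Take $n=\lceil qt/l\rceil$ and use Lemma \ref{LemmaLip} for $\sigma$. We find
$$
\limsup_{q\rightarrow\infty}\frac{|\Lambda_{\sigma}(M,\lceil qt\rceil)-\Lambda_{\tau_l}(M,\lceil qt/l\rceil)|}{q^d}\le\frac{\gamma s(C_0C_1)^{d-1}|t|^d}{l}.
$$
Each $\tau_l$ is convergent on $M$. Letting $l\rightarrow\infty$ shows that $\sigma$ is convergent on $M$.
\end{proof}

Taking $s=1$ and all $v_j=t_j=1$, we obtain Theorem \ref{TheoremI1}.

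\begin{Corollary}\label{CorHK}
With $R$ and $M$ as in Theorem \ref{TheoremMain}, suppose that $\fa_1+\cdots+\fa_r$ is $m_R$-primary. Then $\ell_R(M/(\fa_1^n+\cdots+\fa_r^n)M)$ has $p$-periodic growth of order $d$. In particular, if $(f_1,\ldots,f_r)$ is $m_R$-primary, then
$$
\lim_{e\rightarrow\infty}\frac{\ell_R(M/(f_1^{p^e},\ldots,f_r^{p^e})M)}{p^{ed}}
$$
exists.
\end{Corollary}

We recall the standard example of oscillation, which is discussed in \cite{BLM}.

\begin{Example}\label{ExampleOsc}
Let $R=\mathbb F_p[[x,y]]$ and $f(n)=\ell_R(R/(x^n,y^n,(x+y)^n))$. Then $f(n)/n^2$ does not converge.
\end{Example}

\begin{proof}
Flatness of Frobenius gives $f(pn)=p^2f(n)$. We have $f(1)=1$, while $f(2)=3$ if $p$ is odd, and $f(3)=7$ if $p=2$.
\end{proof}

By the proof of Lemma \ref{LemmaPrim}, the oscillation persists if a large power of $m_R$ is added to each of the three principal ideals. So it also occurs for a sum of three graded families of $m_R$-primary ideals.

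\section{A necessary and sufficient condition for graded families}\label{SecFam}

\begin{Theorem}\label{TheoremFam}
Suppose that $R$ is a local ring of dimension $d>0$ and residue characteristic $p>0$, and let $N$ be the nilradical of $\hat R$. The following are equivalent:
\begin{enumerate}
\item[1)] $\dim N<d$.
\item[2)] If $J_n$ is formed from the $n$-th members of finitely many graded families of $m_R$-primary ideals by a fixed sequence of sums and intersections, then $\ell_R(R/J_n)$ has $p$-periodic growth of order $d$.
\item[3)] For all such $J_n$, the sequence $\ell_R(R/J_{p^e})/p^{ed}$ converges.
\end{enumerate}
\end{Theorem}

\begin{proof}
Assume 1). For a graded family $\{I_n\}$ of $m_R$-primary ideals, Cutkosky's formula states that
\begin{equation}\label{eqVol}
\lim_{n\rightarrow\infty}\frac{\ell_R(R/I_n)}{n^d/d!}=\lim_{l\rightarrow\infty}\frac{e(I_l)}{l^d},
\end{equation}
where $e(I_l)$ is the Hilbert-Samuel multiplicity. This is Theorem 11.5 \cite{C} for $\hat R/N$. Neither side changes on passing from $R$ to $\hat R/N$, because $\dim N<d$.

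Given $l$, choose $b$ with $I_l^b\subset I_1^l$. Then $I_l^{\lceil n/l\rceil+b}\subset I_n$ for all $n$. By (\ref{eqVol}),
\begin{equation}\label{eqFuj}
\lim_{l\rightarrow\infty}\ \lim_{n\rightarrow\infty}\frac{\ell_R(I_n/I_l^{\lceil n/l\rceil+b})}{n^d}=0.
\end{equation}

Call a sequence of submodules $E_n=\sum_jI_{j,n}v_j\subset R^s$ admissible if the finitely many vectors $v_j\in\ZZ^s$ include all $\be_i$, and each $\{I_{j,n}\}_n$ is either a graded family of $m_R$-primary ideals or the constant family $R$. Let $\sigma_l$ be the system $(I_{j,l},v_j)$, and let $t=(1/l,\ldots,1/l)$. By (\ref{eqFuj}) and Lemma \ref{LemmaLip},
$$
\lim_{l\rightarrow\infty}\ \limsup_{n\rightarrow\infty}\frac{|\ell_R(R^s/E_n)-\Lambda_{\sigma_l}(R,\lceil nt\rceil)|}{n^d}=0.
$$
So $\ell_R(R^s/E_n)$ has $p$-periodic growth of order $d$, by Theorem \ref{TheoremMain} and 1) of Lemma \ref{LemmaPer}.

We claim that every $J_n$ as in 2) has the form $(E_n:v)=\{a\in R\mid av\in E_n\}$, with $E_n$ admissible and $v\in\ZZ^s$ fixed. This is clear for a single family. The general case follows by induction from the identities
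$$
\begin{array}{lll}
(E:v)\cap(E':v')&=&(E\oplus E'):(v,v'),\\
(E:v)+(E':v')&=&\bigl((E\oplus E')+R(v,-v')\bigr):(v,0).
\end{array}
$$
Now $\ell_R(R/J_n)=\ell_R(R^s/E_n)-\ell_R(R^s/(E_n+Rv))$, and $E_n+Rv$ is admissible. This proves 2).

That 2) implies 3) is immediate.

Suppose that $\dim N=d$. Choose even integers $i_j$ with $i_1=2$ and $i_{j+1}>2^ji_j$, and put $\rho(n)=i_j/2$ for $i_j\le n<i_{j+1}$. The construction of Dao and Smirnov (proof of Theorem 5.2 \cite{C}) gives a graded family $I_n=m_{\hat R}^n+xm_{\hat R}^{n-\rho(n)}$ in $\hat R$ such that
$$
\ell(\hat R/I_n)=\alpha n^d+\beta(n-\rho(n))^d+O(n^{d-1}),
$$
with $\beta>0$. Its contraction to $R$ is a graded family with the same colengths. The first power of $p$ which is at least $i_j$ shows that $\limsup\rho(q)/q\ge1/(2p)$. The last power of $p$ below $i_{j+1}$ shows that $\liminf\rho(q)/q=0$. Hence 3) fails.
\end{proof}

\section{Applications to asymptotic cohomology}\label{SecApp}

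\begin{Theorem}\label{TheoremCoh}
Suppose that $V$ is a discrete valuation ring with uniformizer $\pi$ and residue characteristic $p>0$, $X$ is a flat projective $V$-scheme of dimension $d$, and $\mathcal L$ is a line bundle on $X$.
\begin{enumerate}
\item[1)] For all integers $i\ge0$ and $c\ge1$, the length $\ell_V(H^i(X,\mathcal L^n/\pi^{cn}\mathcal L^n))$ has $p$-periodic growth of order $d$.
\item[2)] If $\mathcal L$ is ample on the generic fiber and $i>0$, then $\ell_V(H^i(X,\mathcal L^n))$ is finite for $n\gg0$ and has $p$-periodic growth of order $d$.
\end{enumerate}
\end{Theorem}

\begin{proof}
After base change to the localization of $V[T]$ at $(\pi)$, we may assume that the residue field is infinite. Let $X_0$ be the special fiber. Write $\mathcal L=\mathcal A\otimes\mathcal B^{-1}$ with $\mathcal A$ and $\mathcal B$ very ample. Let $S$ be the bihomogeneous coordinate ring of the resulting embedding of $X$ in a product of two projective spaces over $V$. When $\alpha$ and $\beta$ are both large,
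$$
S_{(\alpha,\beta)}=H^0(X,\mathcal A^{\alpha}\otimes\mathcal B^{\beta}),
$$
and the higher cohomology of this line bundle vanishes. Let $\fa$ and $\fb$ be the ideals generated by $S_{(1,0)}$ and $S_{(0,1)}$. The localization $R$ of $S$ at $\pi S+\fa+\fb$ has dimension $d+2$.

For $0\le u,w\le n$, put
$$
\mathcal N=\mathcal L^n\otimes\mathcal A^u\otimes\mathcal B^w,\qquad
f(n,u,w)=\ell_V(H^i(X,\mathcal N/\pi^{cn}\mathcal N)).
$$
A general section of $\mathcal A$ or $\mathcal B$ is a nonzerodivisor on $X_0$. Its zero scheme $D$ is flat over $V$, with special fiber $D_0$ of dimension at most $d-2$. The cohomology of $\mathcal N|_{D_0}$ has dimension $O(n^{d-2})$, uniformly in $u$ and $w$ (see Section 3 of \cite{BGJKM}). So the cohomology of $\mathcal N|_D$ modulo $\pi^{cn}$ has length $O(n^{d-1})$. The restriction sequences now give a constant $\gamma$ with
\begin{equation}\label{eqWin}
|f(n,u,w)-f(n,0,0)|\le\gamma(u+w)n^{d-1}.
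\end{equation}

Choose $b_1,\ldots,b_m\in S_{(0,2)}$ with no common zero on $X$, each a nonzerodivisor on $X_0$. The Koszul complex on $b_1^n,\ldots,b_m^n$ is an exact complex of vector bundles. Tensor it with $\mathcal N/\pi^{cn}\mathcal N$, and put $\overline S=S/\pi^{cn}S$. For $n\gg0$, we find that $H^i(X,\mathcal N/\pi^{cn}\mathcal N)$ is the cohomology in degree $i+1$ of a complex $C^1\rightarrow\cdots\rightarrow C^m$, where
$$
C^k={\textstyle\bigwedge^k}\ZZ^m\otimes\overline S_{(n+u,\,(2k-1)n+w)}.
$$

For $J\subset\{1,\ldots,m\}$, let $\be_J$ be the corresponding basis vector of the exterior algebra, and put $g_J=\prod_{j\notin J}b_j$. Let $\Delta=(n+u,(2m-1)n+w)$. Multiplication by $g_J^n$ embeds the $\be_J$ summand of $C^k$ in $\overline S_{\Delta}\be_J$. Under these embeddings, the differential becomes the map $\partial$ given by exterior multiplication with $\be_1+\cdots+\be_m$, which has integer coefficients. Hence $C^k$ and its image in $C^{k+1}$ are isomorphic to the components of degree $\Delta$ of
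$$
\sum_{\#J=k}g_J^n\overline S\,\be_J\quad\mbox{and}\quad\sum_{\#J=k}g_J^n\overline S\,\partial\be_J.
$$
It follows that $f(n,u,w)$ is a fixed integer linear combination of lengths $\ell_V((S^s/E_n)_{\Delta})$. Here each $E_n$ has the form
$$
E_n=\pi^{cn}S^s+\sum_Jg_J^nS\,v_J,
$$
with vectors $v_J\in\ZZ^s$, possibly zero, which are independent of $n$, $u$ and $w$.

For $\alpha,\beta>0$, the module
$$
S^s/\bigl(E_n+(\fa^{\lceil\alpha n\rceil}+\fb^{\lceil\beta n\rceil})S^s\bigr)
$$
is the sum of the components of $S^s/E_n$ whose two degrees are less than $\lceil\alpha n\rceil$ and $\lceil\beta n\rceil$. Its length is that of a system on $R$. By Theorem \ref{TheoremMain}, this length has $p$-periodic growth of order $d+2$. Let $0<\delta<1$. Taking the alternating sum over $\alpha\in\{1,1+\delta\}$ and $\beta\in\{2m-1,2m-1+\delta\}$, we conclude that
$$
\frac1{\lceil\delta n\rceil^2}\sum_{0\le u,w<\lceil\delta n\rceil}f(n,u,w)
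$$
has $p$-periodic growth of order $d$. By (\ref{eqWin}), this average is within $2\gamma\delta n^d$ of $f(n,0,0)$. Statement 1) follows from 1) of Lemma \ref{LemmaPer}.

For 2), we first show that there is a $c$ such that $\pi^{cn}H^i(X,\mathcal L^n)=0$ for $i>0$ and $n\gg0$. Choose sections of some power $\mathcal L^r$ which embed the generic fiber in $\PP^a$. Their base ideal $\mathcal I$ contains some power $\pi^{c_0}$. Let $\psi:X'\rightarrow X$ be the blow up of $\mathcal I$, and let $g:X'\rightarrow\PP^a_V$ be the morphism defined by the sections. For $0\le j<r$ and $n\gg0$, Serre vanishing for $\psi$ and on $\PP^a_V$ gives
$$
H^i(X,\mathcal I^n\mathcal L^{rn+j})\cong H^i(X',\psi^*\mathcal L^j\otimes g^*\mathcal O(n))\cong H^0(\PP^a_V,(R^ig_*\psi^*\mathcal L^j)(n)).
$$
For $i>0$ this is killed by a fixed power of $\pi$, since $g$ is a closed immersion on the generic fiber. Multiplication by $\pi^{c_0n}$ on $\mathcal L^{rn+j}$ factors through $\mathcal I^n\mathcal L^{rn+j}$. So the required $c$ exists.

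With this $c$, for $i>0$ and $n\gg0$ we have exact sequences
$$
0\rightarrow H^i(X,\mathcal L^n)\rightarrow H^i(X,\mathcal L^n/\pi^{cn}\mathcal L^n)\rightarrow H^{i+1}(X,\mathcal L^n)\rightarrow0.
$$
Statement 2) follows from 1) by descending induction on $i$.
\end{proof}

\end{document}
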